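\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\sphere}{S^{n-1}}
\newcommand{\Ke}{\mathcal{K}_e}
\newcommand{\V}{\overline{V}_{\!q}}
\newcommand{\C}{\widetilde{C}}
\newcommand{\ee}{\varepsilon}
\newcommand{\conv}{\mathrm{conv}\,}

\begin{document}

\title[Uniqueness in the even $L_p$ dual Minkowski problem]{The sharp range of uniqueness in the even $L_p$ dual Minkowski problem for negative $p$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary: 52A20, 52A40; secondary: 52A30, 35J96}
\keywords{Dual curvature measure, Minkowski problem, Aleksandrov problem, Brunn-Minkowski inequality, localization.}

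\begin{abstract}
The set of pairs $(p,q)$ for which an origin-symmetric convex body is determined by its $(p,q)$-dual curvature measure is found, in every dimension, whenever $p<0$ or $q<1$. (At one boundary point, a mild restriction on the body is imposed.) It is bounded by an explicit curve that does not depend on the dimension and is given by $p=q-1$ when $-1\le q<1$. In particular, the even $L_p$ Aleksandrov problem, $p\ne0$, has at most one symmetric solution for all data if and only if $p\ge -1$. The same curve is shown to be the exact threshold for $L_p$ Brunn-Minkowski and Minkowski inequalities for dual volumes, and a uniqueness theorem for dual Orlicz curvature measures is deduced. The proofs rest on a localization theorem that reduces inequalities for even functions to the plane without destroying the symmetry.
\end{abstract}

\maketitle

\section{Introduction}

Two results lie at the center of the classical Brunn-Minkowski theory. One is the Brunn-Minkowski inequality. The other is the theorem of Minkowski and Aleksandrov, which describes the surface area measures and asserts that each comes from only one convex body, up to translation. This uniqueness is a consequence of the inequality and its equality condition. The same pattern has guided the extensions of the theory, beginning with Lutwak's dual \cite{L1} and $L_p$ \cite{L3} theories; see \cite{Sch} for an account. In these extensions, however, existence theorems have far outrun uniqueness theorems, because the necessary inequalities are often missing.

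Huang, Lutwak, Yang, and Zhang \cite{HLYZ16} discovered the dual curvature measures by differentiating the $q$th dual volumes. Lutwak, Yang, and Zhang \cite{LYZ} embedded them in the family $\C_{p,q}(K,\cdot)$, $p,q\in\R$, of $(p,q)$-dual curvature measures. Prescribing $\C_{p,q}(K,\cdot)$ is the $L_p$ dual Minkowski problem, which for a measure with density $f/n$ is the Monge-Amp\`ere equation
\begin{equation}\label{PDE}
h^{1-p}\left(|\bar\nabla h|^2+h^2\right)^{(q-n)/2}\det(\bar\nabla^2h+hI)=f
\end{equation}
on $\sphere$ for the support function $h$ of $K$. It contains the $L_p$ Minkowski problem ($q=n$), the dual Minkowski problem ($p=0$), and the $L_p$ Aleksandrov problem of \cite{HLYZ18} ($q=0$). Our starting point is the work of Gardner, Hug, Weil, Xing, and Ye \cite{GHWXY}, who introduced the still more general dual Orlicz curvature measures $\C_{G,\psi}(K,\cdot)$ and proved variational formulas and an existence theorem for them. The uniqueness question, raised in \cite[Section~8]{LYZ}, is not treated in \cite{GHWXY}. For symmetric bodies it reads:

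\smallskip
{\em For which real $p\neq q$ is every origin-symmetric convex body $K$ determined, among such bodies, by $\C_{p,q}(K,\cdot)$?}
\smallskip

For $p\ge q$, uniqueness (up to dilatation if $p=q$) holds even without symmetry. This was shown by Xi and Zhang \cite{XZ}, after special cases in \cite{HZ,LYZ,Zhao}. For $p<q$ the maximum principle no longer applies to (\ref{PDE}). Sadovsky and Zhang \cite{SZ} proved the relevant inequality for symmetric bodies when $p=1$ and $0<q\le n$. For $p=0$ and $q=n$ it is the logarithmic Brunn-Minkowski inequality, proved in the plane by B\"or\"oczky, Lutwak, Yang, and Zhang \cite{BLYZ} and in all dimensions in the recent preprints \cite{OAI,LSX}; it implies the inequality for $p\ge 0$ and $0<q\le n$. The planar case and the range $q>n$ are studied in \cite{LWZ,Tao,XY}, constant $f$ in \cite{IM}, and further results with $p<q$ can be found in \cite{CTW,DGL}. Mui \cite{Mui1,Mui2} solved the even existence problem for $-1<p<0$ and $q<1+p$. As far as we know, uniqueness for arbitrary even data has not been proved at any point of the region $p<\min\{0,q\}$.

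We determine where it holds. For $q<1$, let
\begin{equation}\label{pstar}
p_*(q)=q-\Lambda(q),\qquad
\Lambda(q)=\begin{cases}1,&\text{if }-1\le q<1,\\[1mm]
\displaystyle\left(\int_0^{\pi/4}\bigl(\sqrt2\cos\theta\bigr)^{-q}\,d\theta\right)^{-1},&\text{if }q\le-1.
\end{cases}
\end{equation}
Theorem~\ref{unique} states that {\em for $n\ge2$ and $q<1$, uniqueness holds if $p\ge p_*(q)$ and fails if $p<p_*(q)$, while for $q\ge1$ it fails for every $p<0$.} There is one proviso. At the single point $(p,q)=(-2,-1)$ we assume that no two-dimensional central section of $K$ is a parallelogram. This is true of all smooth bodies, and it cannot be omitted when $n=2$. For $q=0$ the threshold is $p=-1$, so in combination with \cite{Mui1} we obtain a complete solution of the even $L_p$ Aleksandrov problem for $-1<p<0$. Theorem~\ref{orlicz} extends the uniqueness to the measures $\C_{G,\psi}(K,\cdot)$ in which $G$ is a power or a logarithm and $\psi$ need not be homogeneous.

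Behind these results is Theorem~\ref{main}. If $\V(K)$ is the $q$th mean of the radial function of $K$, it says that for $q<1$ the inequality
$$
\V\bigl((1-t)\cdot K+_p t\cdot L\bigr)\ge\left((1-t)\V(K)^p+t\,\V(L)^p\right)^{1/p}
$$
holds for all origin-symmetric convex bodies if and only if $p\ge p_*(q)$. Without symmetry, it fails for all $p<q$. When $0<q<1$, it is stronger than the inequality that the logarithmic Brunn-Minkowski inequality provides. The latter is used in our proof only in the plane.

The main tool is Theorem~\ref{local}, which decomposes spherical Lebesgue measure into {\em even} measures carried by subspaces of dimension at most two, in such a way that a given function keeps its mean. The pieces are weighted linear images of Lebesgue measure, so the problem they lead to is exactly the original one in dimension one or two. The idea of localizing subject to a linear constraint is due to Lov\'asz and Simonovits \cite{LS}, and our argument is indebted to its extreme point form by Fradelizi and Gu\'edon \cite{FG} and its martingale form by Eldan \cite{Eld}. Those methods break the symmetry, on which everything here depends. The planar inequality is obtained from an eigenvalue estimate for polygons, following the spectral viewpoint of Kolesnikov and Milman \cite{KM} and the local-to-global method of Putterman \cite{Put}.

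Section~\ref{prel} collects notation and background. The localization theorem is proved in Section~\ref{secloc} and the eigenvalue estimate in Section~\ref{secpoly}. Section~\ref{secBM} contains the Brunn-Minkowski and Minkowski inequalities, and Section~\ref{secMink} their applications to Minkowski problems.

\section{Preliminaries and Background}\label{prel}

Throughout, $n\ge2$. The Euclidean unit ball in $\R^n$ is $B^n$, $du$ refers to spherical Lebesgue measure, and $\sigma$ is this measure normalized to be a probability measure on $\sphere$. We write $\Ke^n$ for the class of origin-symmetric compact convex sets in $\R^n$ with interior points, endowed with the Hausdorff metric. The support function, radial function, polar body, and surface area measure of $K\in\Ke^n$ are $h_K$, $\rho_K$, $K^*$, and $S(K,\cdot)$. Recall that $\rho_K=1/h_{K^*}$. The outer unit normal at $x\in\partial K$ is $\nu_K(x)$, and $\alpha_K(u)=\nu_K(\rho_K(u)u)$ is defined for almost all $u\in\sphere$. Standard facts can be found in \cite{Sch}.

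If $\Omega=-\Omega\subset\sphere$ is closed and spans $\R^n$, and $h$ is even, positive, and continuous on $\Omega$, the {\em Aleksandrov body} of $h$ is
$$[h]=\{x\in\R^n:\langle x,u\rangle\le h(u)\text{ for }u\in\Omega\}=\bigl(\conv\{u/h(u):u\in\Omega\}\bigr)^*.$$

\subsection{Dual volumes and curvature measures}
For $t>0$, let $G_q(t)=(t^q-1)/q$ if $q\ne0$ and $G_0(t)=\log t$. Then $G_q$ is strictly increasing, $G_q(1)=0$, and
\begin{equation}\label{Gmon}
G_p(t)<G_{p'}(t)\qquad\text{if }p<p'\text{ and }t\neq1.
\end{equation}
The {\em normalized $q$th dual volume} $\V(K)$ is defined by
$$G_q\bigl(\V(K)\bigr)=\int_{\sphere}G_q(\rho_K)\,d\sigma.$$
It is continuous, homogeneous of degree $1$, and strictly increasing under inclusion. The {\em $(p,q)$-dual curvature measure} of $K$ is given for Borel sets $E\subset\sphere$ by
\begin{equation}\label{Cpq}
\C_{p,q}(K,E)=\frac1n\int_{\alpha_K^{-1}(E)}\frac{\rho_K(u)^q}{h_K(\alpha_K(u))^{p}}\,du
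=\frac1n\int_{\nu_K^{-1}(E)}\langle x,\nu_K(x)\rangle^{1-p}|x|^{q-n}\,d\mathcal H^{n-1}(x).
\end{equation}
It is homogeneous of degree $q-p$ and weakly continuous in $K$, and it is not concentrated on a great subsphere; see \cite{LYZ} or \cite[Proposition~6.2]{GHWXY}. We denote by $\gamma_K$ the probability measure proportional to $\C_{0,q}(K,\cdot)$, the value of $q$ being understood.

Since $\rho_L(u)u\in L$, we have $\rho_L/\rho_K\le (h_L/h_K)\circ\alpha_K$ almost everywhere. Hence
\begin{equation}\label{rigid}
h_L=h_K\ \ \gamma_K\text{-a.e.}\quad\text{and}\quad\V(L)=\V(K)\qquad\Longrightarrow\qquad K=L.
\end{equation}
Also, $h_{[h]}\le h$ on $\Omega$, and $\gamma_{[h]}$ is concentrated on the subset of $\Omega$ where equality holds. We shall need the following case of the variational formula \cite[Theorem~5.3 and Remark~5.4]{GHWXY} (see also \cite{HLYZ16,LYZ}). If $g$ is even and continuous on $\Omega$ and $G_p(h_\ee)=G_p(h_0)+\ee g$, then
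\begin{equation}\label{var}
\frac{d}{d\ee}\log\V([h_\ee])\Big|_{\ee=0}=\int_\Omega g\,h_0^{-p}\,d\gamma_{[h_0]}.
\end{equation}

\subsection{$L_p$ combinations}
Let $p\in\R$, $K,L\in\Ke^n$, and $0\le t\le1$. The {\em $L_p$ combination} of $K$ and $L$ is
\begin{equation}\label{comb}
K_t=(1-t)\cdot K+_pt\cdot L=[h_t],\quad\text{where}\quad G_p(h_t)=(1-t)G_p(h_K)+tG_p(h_L).
\end{equation}
We study the Brunn-Minkowski inequality
\begin{equation}\label{BM}
G_p\bigl(\V(K_t)\bigr)\ge(1-t)\,G_p\bigl(\V(K)\bigr)+t\,G_p\bigl(\V(L)\bigr),\qquad 0<t<1,
\end{equation}
and the Minkowski inequality
\begin{equation}\label{M}
\int_{\sphere}G_p\left(\frac{h_L}{h_K}\right)d\gamma_K\ge G_p\left(\frac{\V(L)}{\V(K)}\right).
\end{equation}
We say that one of them {\em holds in $\R^n$} if it is valid for all $K,L\in\Ke^n$ (and all $t$). Both are equalities if $K$ and $L$ are dilatates. If $a,b>0$ and $G_p(c)=(1-t)G_p(a)+tG_p(b)$, then $(1-t)\cdot aK+_pt\cdot bL=cK_{t'}$, where $t'=t(b/c)^p$. It follows that in discussing (\ref{BM}) or (\ref{M}), including the cases of equality, we may assume that
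\begin{equation}\label{norm}
\V(K)=\V(L)=1.
\end{equation}
Both right-hand sides are then zero. The arguments in the next lemma are standard.

\begin{lemma}\label{equiv}
Let $p,q\in\R$.

\noindent{\rm(i)} Inequality \eqref{BM} holds in $\R^n$ if and only if \eqref{M} does. In this case, if $K$ and $L$ give equality in \eqref{M}, they give equality in \eqref{BM}.

\noindent{\rm(ii)} If the inequalities hold in $\R^n$ for $p$, they hold for each $p'>p$, with equality only for dilatates.
\end{lemma}

\begin{proof}
Assume (\ref{norm}). If (\ref{BM}) holds in $\R^n$, then $\Phi(t)=G_p(\V(K_t))$ is concave, because $\frac12\cdot K_s+_p\frac12\cdot K_t\subset K_{(s+t)/2}$. We have $\Phi(0)=\Phi(1)=0$ and, by (\ref{var}),
\begin{equation}\label{der}
\Phi'(0)=\int_{\sphere}G_p(h_L/h_K)\,d\gamma_K.
\end{equation}
This gives (\ref{M}), and equality forces $\Phi\equiv0$. Conversely,
\begin{equation}\label{conv}
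(1-t)\int_{\sphere}G_p(h_K/h_{K_t})\,d\gamma_{K_t}+t\int_{\sphere}G_p(h_L/h_{K_t})\,d\gamma_{K_t}=0,
\end{equation}
since $h_{K_t}=h_t$ $\gamma_{K_t}$-almost everywhere. Applying (\ref{M}) to both terms, we get $\V(K_t)\ge1$. This proves (i).

By (\ref{Gmon}) and (\ref{rigid}), inequality (\ref{M}) for $p$ implies (\ref{M}) for $p'$, with equality only if $K=L$. Then (\ref{conv}) for $p'$ yields (\ref{BM}) for $p'$, with equality only if $K=K_t=L$.
\end{proof}

The following lemma is a known consequence of Pr\'ekopa's theorem; compare \cite{Sar,XY}.

\begin{lemma}\label{prekopa}
If \eqref{BM} holds in $\R^n$ for $p=0$ and $q=n$, then it holds in $\R^n$ for $p=0$ and $0<q<n$.
\end{lemma}

\begin{proof}
Since $K_t\cap e^sB^n=[\min\{h_t,e^s\}]$ and $\log\min\{h_t,e^s\}$ is concave in $(t,s)$, the hypothesis implies that the volume $A(t,s)$ of this body is log-concave in $(t,s)$. Marginals of log-concave functions are log-concave \cite{Pre}, and
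$$(n-q)\int_\R A(t,s)e^{(q-n)s}\,ds=\int_{K_t}|x|^{q-n}\,dx$$
is a constant multiple of $\V(K_t)^q$.
\end{proof}

For $n=2$, the hypothesis is the planar logarithmic Brunn-Minkowski inequality of \cite{BLYZ}.

\section{A localization theorem for even measures}\label{secloc}

Fix $q<1$. For $1\le d\le n$ and an injective linear map $T:\R^d\to\R^n$, let $\widehat T(u)=Tu/|Tu|$. Let $\omega_T$ be the image under $\widehat T$ of the probability measure on $S^{d-1}$ proportional to $|Tu|^{-q}\,du$. We call $\omega_T$ an {\em elliptic measure of rank $d$}. It is even, and its support is $\sphere\cap T\R^d$. Note that $\sigma$ is elliptic. We write $\omega(f)$ for the integral of $f$ with respect to a measure $\omega$.

For $K\in\Ke^n$, the preimage $T^{-1}K\in\Ke^d$ is a linear copy of the section $K\cap T\R^d$, with radial function $\rho_K(\widehat Tu)/|Tu|$. Therefore
\begin{equation}\label{section}
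\omega_T\bigl(G_q(\rho_K)\bigr)=G_q\left(\frac{\V(T^{-1}K)}{\V(T^{-1}B^n)}\right),
\end{equation}
where the dual volumes are taken in $\R^d$.

\begin{lemma}\label{compact}
For each $k$, the set of elliptic measures of rank at most $k$ is weakly compact.
\end{lemma}

\begin{proof}
Let $X$ be a centered Gaussian vector with covariance matrix $\Sigma=TT^{t}$. Polar coordinates in $\R^d$ show that for $\phi\in C(\sphere)$,
\begin{equation}\label{gauss}
\omega_T(\phi)=\frac{\mathbb E\,|X|^{-q}\phi(X/|X|)}{\mathbb E\,|X|^{-q}}.
\end{equation}
It suffices to show that the right-hand side is continuous on the compact set of positive semidefinite $\Sigma$ with trace $1$. Write $X=\Sigma^{1/2}Y$, where $Y$ is standard Gaussian in $\R^n$. Then $n^{-1/2}|\langle Y,e\rangle|\le|X|\le|Y|$, where $e$ is a unit eigenvector for the largest eigenvalue of $\Sigma$. Since $q<1$, the variables $|X|^{-q}$ are uniformly integrable, and the continuity follows.
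\end{proof}

The next lemma is the only place where $d\ge3$ is needed.

\begin{lemma}\label{forms}
Let $d\ge3$, let $\eta$ be a probability measure on $S^{d-1}$, and let $f\in C(S^{d-1})$. There are quadratic forms $B_1,\dots,B_l$ and $C$ on $\R^d$, with $B_1\neq0$, such that $\eta(B_k)=\eta(fB_k)=0$ for all $k$ and
$$B_1^2+\dots+B_l^2=C\qquad\text{on }S^{d-1}.$$
\end{lemma}

\begin{proof}
Let $f_0=f-\eta(f)$. Choose orthonormal coordinates in which the symmetric matrix with entries $\eta(f_0u_iu_j)$ is diagonal, with diagonal $\zeta\in\R^d$. As $d\ge3$, there is a nonzero $b\in\R^d$ orthogonal to both $\zeta$ and $(1,\dots,1)$. Let $A_1(u)=\sum_ib_iu_i^2$, and let $A_2,\dots,A_l$ be the forms $(b_i-b_j)u_iu_j$, $i<j$. Then $\eta(f_0A_k)=0$ for all $k$, the form $A_1$ is not constant on $S^{d-1}$, and
$$\Bigl(\sum_ib_iu_i^2\Bigr)^2+\sum_{i<j}(b_i-b_j)^2u_i^2u_j^2=|u|^2\sum_ib_i^2u_i^2.$$
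Thus $\sum_kA_k^2$ is divisible by $|u|^2$. This remains true when $A_k$ is replaced by $B_k=A_k-\eta(A_k)|u|^2$, and these forms have the required properties.
\end{proof}

\begin{theorem}\label{local}
Let $q<1$ and let $f\in C(\sphere)$ satisfy $\sigma(f)=0$. Let $\mathcal N$ be the set of elliptic measures $\omega$ of rank at most two with $\omega(f)=0$. Then there is a Borel probability measure $\Pi$ on $\mathcal N$ such that
$$\sigma(g)=\int_{\mathcal N}\omega(g)\,d\Pi(\omega)\qquad\text{for all }g\in C(\sphere).$$
\end{theorem}

\begin{proof}
Fix $g\in C(\sphere)$ and a sequence $(\phi_j)_{j\ge1}$ dense in the unit ball of $C(\sphere)$. For a positive integer $m$, the functional
$$\Psi(\omega)=\omega(g)+m\,\omega(f)^2-\frac1m\sum_{j\ge1}2^{-j}\omega(\phi_j)^2$$
is weakly continuous, so by Lemma~\ref{compact} it attains its minimum over all elliptic measures at some $\omega=\omega_T$. We claim that the rank $d$ of $\omega$ is at most two.

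Suppose that $d\ge3$. Let $\eta$ be the probability measure on $S^{d-1}$ proportional to $|Tu|^{-q}\,du$, and regard functions on $\sphere$ as functions on $S^{d-1}$ by composing them with $\widehat T$. Let $s=(d-q)/2>0$. If $B$ is a small quadratic form on $\R^d$, identified with its symmetric matrix, then (\ref{gauss}) and polar coordinates show that the elliptic measure belonging to $T(I+B)^{-1/2}$ is
\begin{equation}\label{pert}
\phi\mapsto\frac{\eta\bigl(\phi\,(1+B)^{-s}\bigr)}{\eta\bigl((1+B)^{-s}\bigr)}.
\end{equation}
Take $B_1,\dots,B_l$ and $C$ from Lemma~\ref{forms}. For small $\ee>0$, let $\omega_k^\pm$ be the measure (\ref{pert}) with
$$B=\pm\ee B_k+\ee^2\,\frac{s+1}{2l}\,C.$$
On $S^{d-1}$ we have $(1+B)^{-s}=1\mp s\ee B_k+\ee^2D_k+O(\ee^3)$, where $D_k=\frac12s(s+1)(B_k^2-C/l)$ and hence $\sum_kD_k=0$. Since $\eta(B_k)=0$,
$$\omega_k^\pm(\phi)=\omega(\phi)\mp s\ee\,\eta(\phi B_k)+\ee^2\bigl(\eta(\phi D_k)-\eta(\phi)\eta(D_k)\bigr)+O(\ee^3),$$
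uniformly for $\phi$ in bounded subsets of $C(\sphere)$. Averaging over the $2l$ choices of index and sign, we find that the mean of $\omega_k^\pm(\phi)$ is $\omega(\phi)+O(\ee^3)$, while that of $\omega_k^\pm(\phi)^2$ is
$$\omega(\phi)^2+\frac{s^2\ee^2}{l}\sum_k\eta(\phi B_k)^2+O(\ee^3).$$
Because $\eta(fB_k)=0$, the mean of $\Psi(\omega_k^\pm)$ equals
$$\Psi(\omega)-\frac{s^2\ee^2}{lm}\sum_{j,k}2^{-j}\eta(\phi_jB_k)^2+O(\ee^3).$$
The last sum is positive, since $B_1\ne0$, $\eta$ has full support, $\widehat T$ is an embedding, and $(\phi_j)$ is dense. This contradicts the minimality of $\omega$ and proves the claim.

Denote the minimizer by $\omega^{(m)}$. From $\Psi(\omega^{(m)})\le\Psi(\sigma)$ we obtain
$$\omega^{(m)}(g)+m\,\omega^{(m)}(f)^2\le\sigma(g)+1/m.$$
By Lemma~\ref{compact}, a subsequence converges as $m\to\infty$ to an $\omega\in\mathcal N$ with $\omega(g)\le\sigma(g)$. Thus $\mathcal N$ is nonempty and compact, and $\min_{\omega\in\mathcal N}\omega(g)\le\sigma(g)$ for every $g\in C(\sphere)$. The barycenters of probability measures on $\mathcal N$ form a weakly compact convex set containing $\mathcal N$. We have shown that no $g$ separates $\sigma$ from this set, so $\sigma$ belongs to it by the Hahn-Banach theorem.
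\end{proof}

For $q=0$, the densities of the elliptic measures of rank $n$ are Poisson kernels for $SL(n)/SO(n)$, and the cancellation $\sum_kD_k=0$ is related to their harmonicity; see \cite{Fur}.

\section{Variational formulas and an eigenvalue estimate for polygons}\label{secpoly}

Let $q\in\R$ and let $P\in\Ke^2$ be a polygon with $2N$ edges. Number the edges counterclockwise by $i\in\mathbb Z$, so that their outer unit normals satisfy $u_{i+N}=-u_i$, and put $\xi_i=u_i/h_P(u_i)$. Let $x_i$ be the vertex between edges $i$ and $i+1$, let $\theta_i$ be its polar angle, with $\theta_{i+N}=\theta_i+\pi$, and regard $\rho=\rho_P$ as a function of the polar angle. As $\langle\xi_i,x_i\rangle=\langle\xi_{i+1},x_i\rangle=1$, there are $c_i>0$ such that
$$\xi_{i+1}-\xi_i=c_ix_i^\perp,$$
where $\perp$ denotes rotation by $\pi/2$. Let
$$m_i=\int_{\theta_{i-1}}^{\theta_i}\rho^q\,d\theta\qquad\text{and}\qquad R_i=c_i|x_i|^{2-q}.$$
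All scalar sequences below, other than $(\theta_i)$, have period $N$, and sums extend over $1,\dots,N$.

The polygon $P^*$ has vertices $\xi_i$, so it is the sum of the segments $\frac12c_i[-x_i^\perp,x_i^\perp]$. Hence $S(P^*,\cdot)$ has mass $c_i|x_i|$ at $\pm x_i/|x_i|$, and the equation $h_{P^*}(x_i)=1$ becomes
\begin{equation}\label{zono}
\sum_jc_j|\det(x_i,x_j)|=2\qquad\text{for each }i.
\end{equation}
Define
\begin{equation}\label{lambda}
\lambda_q(P)=\min\left\{\sum_i\frac{(z_{i+1}-z_i)^2}{R_i}:\ \sum_im_iz_i=0,\ \sum_im_iz_i^2=1\right\}>0.
\end{equation}
If $z$ is a minimizer, $\lambda=\lambda_q(P)$, and $y_i=(z_{i+1}-z_i)/R_i$, then the Euler-Lagrange equation and the definitions give
\begin{equation}\label{EL}
y_i-y_{i-1}=-\lambda m_iz_i,\qquad\sum_iR_iy_i=0,\qquad\sum_iR_iy_i^2=\lambda.
\end{equation}

\begin{lemma}\label{second}
Let $p,q\in\R$. For $t$ in an open interval, let $P_t\in\Ke^2$ be polygons with the same edge normals $u_i$, such that each $G_p(h_{P_t}(u_i))$ is an affine function of $t$. Put $z_i=\frac{d}{dt}\log h_{P_t}(u_i)$, $M=\sum_im_i$, and $\bar z=\sum_im_iz_i/M$. Then
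$$\frac{d^2}{dt^2}G_p\bigl(\V(P_t)\bigr)=\frac{\V(P_t)^p}{M}\left((q-p)\sum_im_i(z_i-\bar z)^2-\sum_i\frac{(z_{i+1}-z_i)^2}{R_i}\right).$$
Consequently, if \eqref{BM} holds in $\R^2$, then $\lambda_q(P)\ge q-p$ for all polygons $P\in\Ke^2$.
\end{lemma}

\begin{proof}
We have $\xi_i'=-z_i\xi_i$ and $z_i'=-pz_i^2$. Differentiating $\langle\xi_{i+1}-\xi_i,x_i/|x_i|\rangle=0$, we get $\theta_i'=(z_{i+1}-z_i)/(c_i|x_i|^2)$. With $y_i=(z_{i+1}-z_i)/R_i$, it follows that $m_i'=qm_iz_i+y_i-y_{i-1}$ and $M'=qM\bar z$. Let $v=\log\V(P_t)$. By (\ref{var}), $v'=\bar z$, so summation by parts yields
$$Mv''=\sum_i(m_i'z_i+m_iz_i')-M'\bar z=(q-p)\sum_im_iz_i^2-qM\bar z^2-\sum_iR_iy_i^2.$$
The second derivative of $G_p(e^v)$ is $e^{pv}(v''+p\bar z^2)$, and the formula follows.

Given $P$ and any sequence $z$, the equations $G_p(h_{P_t}(u_i)/h_P(u_i))=tz_i$ define such a family for small $|t|$. Since $\frac12\cdot P_t+_p\frac12\cdot P_{-t}\subset P$, inequality (\ref{BM}) makes the second derivative at $t=0$ nonpositive.
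\end{proof}

In particular, by \cite{BLYZ} and Lemma~\ref{prekopa},
\begin{equation}\label{loglocal}
\lambda_a(P)\ge a\qquad\text{for }0<a<2.
\end{equation}

For $0<\phi<\pi/2$, let
$$J(\phi)=\frac{\sin\phi\,\cos^{1-q}\phi}{\int_0^\phi\cos^{-q}\theta\,d\theta}.$$
If $P$ is the rectangle with vertices $(\pm\cos\phi,\pm\sin\phi)$, then $R_1=R_2=2/\sin2\phi$ by (\ref{zono}), while $m_1$ and $m_2$ are $\sin2\phi/J(\phi)$ and $\sin2\phi/J(\pi/2-\phi)$. Therefore
\begin{equation}\label{rect}
\lambda_q(P)=\left(\frac1{R_1}+\frac1{R_2}\right)\left(\frac1{m_1}+\frac1{m_2}\right)=J(\phi)+J(\pi/2-\phi).
\end{equation}
This explains the constant $\Lambda(q)$ in (\ref{pstar}).

\begin{lemma}\label{Jlemma}
If $q<1$, the infimum of $J(\phi)+J(\pi/2-\phi)$ over $0<\phi<\pi/2$ is $\Lambda(q)$, and $\Lambda(q)\le1$. The infimum is not attained if $q>-1$, and is attained only at $\phi=\pi/4$ if $q<-1$.
\end{lemma}

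\begin{proof}
The sum tends to $1$ as $\phi\to0$. Let $r=-q$. If $r\le1$, then $\cos^r\theta\le\cos^{r-1}\phi\,\cos\theta$ on $[0,\phi]$, so $J(\phi)\ge\cos^2\phi$, with strict inequality if $r<1$. This settles the case $q\ge-1$.

Let $r>1$ and write $J(\phi)=F(x)$, where $x=\sin^2\phi$. As $2F(1/2)=\Lambda(q)$, it suffices to prove that $F''>0$. The substitution $\tan\theta=\tau\tan\phi$ gives
$$\frac1{F(x)}=\int_0^1\bigl(1-x(1-\tau^2)\bigr)^{-1-r/2}\,d\tau.$$
Thus $F$ is smooth on $[0,1)$, $F'<0$, $F(0)=1$, and $F'(0)=-(r+2)/3>-r$. Logarithmic differentiation of $J$ shows that $2x(1-x)F'=F\cdot(1-(r+2)x-F)$. Differentiating twice more, we obtain
$$2x(1-x)F'''+\bigl(3+(r-6)x+2F\bigr)F''=-2F'\cdot(r+F').$$
At $x=0$ this gives $F''(0)>0$. If $F''$ had a first zero $x_0\in(0,1)$, then $F'''(x_0)\le0$ and $-r<F'(0)<F'(x_0)<0$, contrary to the last equation.
\end{proof}

We call $K\in\Ke^2$ {\em exceptional} if $q=-1$ and $K$ is a rectangle, or $q<-1$ and $K$ is a square. For $q>-1$, no body is exceptional.

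\begin{lemma}\label{twopoint}
Let $q\le0$, let $K\in\Ke^2$, and let $x,x'\in\partial K$ be linearly independent. Let $m_\pm$ be the integral of $\rho_K^q$ over the angle between $x$ and $\pm x'$. Then
$$\Delta_K(x,x')=\frac{|\det(x,x')|}{2\Lambda(q)}\left(|x|^{q-2}+|x'|^{q-2}\right)-\left(\frac1{m_+}+\frac1{m_-}\right)^{-1}\ge0,$$
and the inequality is strict unless $K$ is exceptional.
\end{lemma}

\begin{proof}
Let $r=-q\ge0$, $a=1/|x|$, and $b=1/|x'|$. We may assume that $x$ and $x'$ have polar angles $-\phi$ and $\phi$, where $0<\phi<\pi/2$. Since $[x,x']\subset K$, for $0\le\theta<\phi$ we have
\begin{equation}\label{chord}
\frac1{\rho_K(\theta)}\le\frac{\cos\theta}{\cos\phi}\,a_1\qquad\text{and}\qquad\frac1{\rho_K(-\theta)}\le\frac{\cos\theta}{\cos\phi}\,b_1,
\end{equation}
where $a_1=sa+(1-s)b$, $b_1=(1-s)a+sb$, and $s=\frac12(1-\tan\theta/\tan\phi)$. Now
\begin{equation}\label{ab}
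ab\,(a_1^r+b_1^r)\le a_1b_1(a_1^r+b_1^r)\le a_1^{r+2}+b_1^{r+2}\le a^{r+2}+b^{r+2},
\end{equation}
and the last step is strict if $a\ne b$. As $|\det(x,x')|=\sin2\phi/(ab)$, integration yields
$$m_+\le\frac{|\det(x,x')|}{2J(\phi)}\left(a^{r+2}+b^{r+2}\right).$$
The same bound holds for $m_-$ with $\pi/2-\phi$ in place of $\phi$, so $\Delta_K(x,x')\ge0$ by Lemma~\ref{Jlemma}. If equality holds, that lemma shows that $q\le-1$, and that $\phi=\pi/4$ if $q<-1$. Equality in (\ref{chord}) and (\ref{ab}), for both angles, then gives $K=\conv\{\pm x,\pm x'\}$ and $|x|=|x'|$. Thus $K$ is exceptional.
\end{proof}

\begin{theorem}\label{gap}
Let $q<1$. Then $\lambda_q(P)\ge\Lambda(q)$ for all polygons $P\in\Ke^2$. If $K\in\Ke^2$ is not exceptional, there is a $\delta>0$ such that $\lambda_q(P)\ge\Lambda(q)+\delta$ for all polygons $P\in\Ke^2$ in some neighborhood of $K$.
\end{theorem}

\begin{proof}
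Let $\lambda$, $z$, and $y$ be as in (\ref{EL}), and let $R=\sum_iR_i$.

\smallskip
\noindent{\em Case 1: $q\le0$.} For $1\le i<j\le N$, let $m_+=\sum_{i<k\le j}m_k$ and $m_-=\sum_{j<k\le i+N}m_k$. These are the numbers in Lemma~\ref{twopoint} for $x_i,x_j\in\partial P$. By (\ref{EL}),
$$y_i-y_j=\lambda\sum_{i<k\le j}m_kz_k=-\lambda\sum_{j<k\le i+N}m_kz_k.$$
Applying the Cauchy-Schwarz inequality to each sum and adding, we get $(y_i-y_j)^2(1/m_++1/m_-)\le\lambda^2$. By (\ref{EL}) again,
\begin{align*}
\lambda R&=\sum_{i<j}R_iR_j(y_i-y_j)^2\\
&\le\lambda^2\sum_{i<j}\left(\frac{|\det(x_i,x_j)|}{2\Lambda(q)}\,(c_iR_j+c_jR_i)-R_iR_j\,\Delta_P(x_i,x_j)\right).
\end{align*}
In view of (\ref{zono}), the first terms add up to $R/\Lambda(q)$. Hence
\begin{equation}\label{trace}
\frac1\lambda\le\frac1{\Lambda(q)}-\frac1R\sum_{i<j}R_iR_j\,\Delta_P(x_i,x_j)\le\frac1{\Lambda(q)}.
\end{equation}

Suppose that $K$ is not exceptional, and choose linearly independent $u$ and $u'$ in the support of $S(K^*,\cdot)$. By Lemma~\ref{twopoint} and continuity, there are open arcs $U\ni u$ and $U'\ni u'$, with $U\cap\pm U'=\emptyset$, such that $\Delta_P(x,x')$ is bounded below by a positive constant when $P$ is near $K$ and the directions of $x$ and $x'$ lie in $\pm U$ and $\pm U'$. For $P$ near $K$, the weak continuity of surface area measures shows that $S(P^*,U)$ and $S(P^*,U')$ are bounded away from zero and $S(P^*,S^1)$ is bounded. Moreover, $R_i$ is comparable to the mass $c_i|x_i|$ of $S(P^*,\cdot)$ at $x_i/|x_i|$. So the term subtracted in (\ref{trace}) is bounded away from zero.

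\smallskip
\noindent{\em Case 2: $0<q<1$.} We compare the indices $q$ and $2-q$. For $a\in\R$ and a Lipschitz function $w$ of period $\pi$, let
$$A_a(w)=\int_0^\pi (w')^2\rho^{-a}\,d\theta\qquad\text{and}\qquad S_a(w)=\sum_ic_i|x_i|^{2-a}w(\theta_i)^2.$$
We first show that
\begin{equation}\label{dual}
\sum_ic_i|x_i|^{2-a}w(\theta_i)=0\qquad\Longrightarrow\qquad A_a(w)\ge\lambda_a(P)\,S_a(w).
\end{equation}
Let $\widetilde m_i$ and $\widetilde R_i$ be the weights for the index $a$. The hypothesis provides a periodic sequence $\zeta$ with $\zeta_{i+1}-\zeta_i=\widetilde R_iw(\theta_i)$ and $\sum_i\widetilde m_i\zeta_i=0$. Summation by parts, the Cauchy-Schwarz inequality, and (\ref{lambda}) give
$$S_a(w)=-\sum_i\zeta_i\int_{\theta_{i-1}}^{\theta_i}w'\,d\theta\le\Bigl(A_a(w)\sum_i\widetilde m_i\zeta_i^2\Bigr)^{1/2}\le\left(\frac{A_a(w)S_a(w)}{\lambda_a(P)}\right)^{1/2},$$
which proves (\ref{dual}).

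By (\ref{EL}), there is a Lipschitz function $Y$ of period $\pi$ with $Y(\theta_i)=y_i$ and $Y'=-\lambda z_i\rho^q$ on $(\theta_{i-1},\theta_i)$. For each constant $b$, we have $A_q(Y+b)=\lambda^2$ and $S_q(Y+b)=\lambda+b^2R$. Put $k=1/\rho$ and $Y+b=k^{1-q}w$, and choose $b$ so that $w$ satisfies the hypothesis of (\ref{dual}) with $a=2-q$. Let
$$A=A_{2-q}(w),\qquad S=S_{2-q}(w)=S_q(Y+b)\ge\lambda,\qquad W=\int_0^\pi k^{2-q}w^2\,d\theta.$$
By (\ref{loglocal}) and (\ref{dual}), $A\ge(2-q)S$. Next, almost everywhere,
$$k^q\bigl((k^{1-q}w)'\bigr)^2=k^{2-q}(w')^2+(1-q)\,k'\,(k^{1-q}w^2)'.$$
Since $k=h_{P^*}$, we have $k''+k=\sum_ic_i|x_i|\delta_{\theta_i}$ in the sense of distributions on $\R/\pi\mathbb Z$. Integration by parts therefore yields
\begin{equation}\label{ident}
\lambda S\ge\lambda^2=A_q(Y+b)=A+(1-q)(W-S)\ge S+(1-q)W.
\end{equation}
Thus $\lambda\ge1+(1-q)W/S>1=\Lambda(q)$.

It remains to bound $W/S$ from below when $P$ is near $K$, and we may assume that $\lambda\le2$. Then $A\le3S$ by (\ref{ident}). Now $\rho$, $1/\rho$, and $\sum_ic_i|x_i|$ are bounded for $P$ near $K$, and $\max w^2\le\pi^{-1}\|w\|_2^2+2\|w\|_2\|w'\|_2$. Hence
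$$S\le c\,\bigl(W+\sqrt{AW}\bigr)\le c\,\bigl(W+\sqrt{3SW}\bigr),$$
where $c$ depends only on $K$ and $q$. This gives the required bound.
\end{proof}

\section{Brunn-Minkowski and Minkowski inequalities for dual volumes}\label{secBM}

We first integrate Theorem~\ref{gap}, by the method used for volume in \cite{Put}.

\begin{lemma}\label{global}
Let $p,q\in\R$, let $h_0$ and $h_1$ be even, positive, and continuous on $S^1$, and let $G_p(h_t)=(1-t)G_p(h_0)+tG_p(h_1)$. Suppose that $\lambda_q(P)\ge q-p$ for all polygons $P$ in an open subset $\mathcal U$ of $\Ke^2$ that contains $[h_t]$ for $0\le t\le1$. Then $G_p(\V([h_t]))$ is concave on $[0,1]$.
\end{lemma}

\begin{proof}
Let $\Omega=-\Omega\subset S^1$ be finite and let $P_t$ be the Aleksandrov body of the restriction of $h_t$ to $\Omega$. As $\Omega$ becomes dense, $P_t\to[h_t]$ uniformly in $t$. We may therefore assume that all $P_t$ lie in $\mathcal U$, and need only prove that $\Phi(t)=G_p(\V(P_t))$ is concave. By (\ref{var}) and weak continuity, $\Phi$ is continuously differentiable.

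A vector $u\in\Omega$ fails to be an edge normal of $P_t$ exactly when $u=au'+bu''$ and $h_t(u)-ah_t(u')-bh_t(u'')\ge0$ for some $a,b>0$ and linearly independent $u',u''\in\Omega$. Only finitely many functions of $t$ occur here, and each is real analytic near $[0,1]$. So $[0,1]$ splits into finitely many intervals, in the interior of each of which the set of edge normals is constant. There $\Phi''\le0$ by Lemma~\ref{second}. Hence $\Phi'$ is nonincreasing.
\end{proof}

\begin{proposition}\label{plane}
Let $q<1$ and $p=p_*(q)$. Then \eqref{BM} holds in $\R^2$. If equality holds for some $t$, then $K$ and $L$ are dilatates, or $q=-1$ and both are rectangles.
\end{proposition}

\begin{proof}
Assume (\ref{norm}), and let $h_t$ be given by (\ref{comb}). By Theorem~\ref{gap} and Lemma~\ref{global}, $\Phi(t)=G_p(\V(K_t))$ is concave, which gives (\ref{BM}). Suppose that equality holds for some $t\in(0,1)$. Then $\Phi\equiv0$. Since $G_p(h_\tau/h_K)=\tau G_p(h_L/h_K)$, it follows from (\ref{der}) that
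\begin{equation}\label{zero}
\V([h_\tau])=1\qquad\text{and}\qquad\int_{S^1}G_p(h_\tau/h_K)\,d\gamma_K=0\qquad\text{for }0\le\tau\le1.
\end{equation}

Suppose that $K$ is not exceptional. Take $\delta$ from Theorem~\ref{gap} and let $p'=p-\delta$. For small $\tau>0$, Lemma~\ref{global} applies to the functions $h_K$ and $h_\tau$ and the exponent $p'$. The resulting concave function vanishes at both endpoints, so its derivative at $0$ is nonnegative. By (\ref{var}), this means that $\int G_{p'}(h_\tau/h_K)\,d\gamma_K\ge0$. Comparing with (\ref{zero}) and (\ref{Gmon}), we see that $h_\tau=h_K$, and hence $h_L=h_K$, $\gamma_K$-almost everywhere. Then $K=L$ by (\ref{rigid}). The same conclusion holds if $L$ is not exceptional.

It remains to treat the case when $q<-1$ and both bodies are squares. Let $L'$ be the smallest rectangle containing $L$ with sides parallel to those of $K$. Then $h_{L'}=h_L$ on the support of $\gamma_K$. By Lemma~\ref{equiv}(i), inequality (\ref{M}) holds for $K$ and $L'$, and (\ref{zero}) with $\tau=1$ gives $\V(L')\le1=\V(L)$. So $L=L'$ is a square with sides parallel to those of $K$, and $K=L$ by (\ref{norm}).
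\end{proof}

The equality and uniqueness statements that follow involve the condition
\begin{equation}\label{E}
\begin{gathered}
(p,q)\ne(-2,-1),\ \text{ or}\\
\text{no section of $K$ by a two-dimensional subspace is a parallelogram.}
\end{gathered}
\end{equation}

\begin{theorem}\label{main}
Let $n\ge2$, $q<1$, and $p\in\R$. Inequalities \eqref{BM} and \eqref{M} hold for all $K,L\in\Ke^n$ if and only if $p\ge p_*(q)$. If $p\ge p_*(q)$ and \eqref{E} is satisfied, equality holds in either of them if and only if $K$ and $L$ are dilatates.
\end{theorem}

\begin{proof}
By Lemma~\ref{equiv}, for the sufficiency and the equality conditions it is enough to consider (\ref{BM}) with $p=p_*(q)$. Assume (\ref{norm}), fix $t\in(0,1)$, and let
$$f=G_q(\rho_L)-G_q(\rho_K)\qquad\text{and}\qquad g=G_q(\rho_{K_t})-G_q(\rho_K).$$
Then $\sigma(f)=0$, and we must show that $\sigma(g)\ge0$. Let $\mathcal N$ and $\Pi$ be as in Theorem~\ref{local}.

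Let $\omega_T\in\mathcal N$ have rank $d\in\{1,2\}$. Put $K'=T^{-1}K$, $L'=T^{-1}L$, and $K'_t=(1-t)\cdot K'+_pt\cdot L'\subset\R^d$. We claim that $K'_t\subset T^{-1}K_t$. Indeed, let $x\in K_t'$ and $u\in\sphere$, and let $v$ be the image of $u$ under the transpose of $T$. If $v\neq0$, then $\langle Tx,u\rangle=\langle x,v\rangle$ is at most the weighted $p$th mean of $h_{K'}(v)$ and $h_{L'}(v)$. Since $h_{K'}(v)\le h_K(u)$ and $h_{L'}(v)\le h_L(u)$, we get $\langle Tx,u\rangle\le h_t(u)$. This is trivial if $v=0$, so the claim holds.

By (\ref{section}), the equation $\omega_T(f)=0$ says that $\V(K')=\V(L')$. If $d=1$, this means that $K'=L'$. If $d=2$, Proposition~\ref{plane} applies. In both cases,
\begin{equation}\label{chain}
\V(T^{-1}K_t)\ge\V(K_t')\ge\V(K').
\end{equation}
By (\ref{section}) again, $\omega_T(g)\ge0$. Integrating with respect to $\Pi$, we obtain $\sigma(g)\ge0$.

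If $\sigma(g)=0$, equality holds throughout (\ref{chain}) for $\Pi$-almost all $\omega_T$. When $q=-1$, condition (\ref{E}) ensures that $K'$ is not a rectangle. So Proposition~\ref{plane} gives $K'=L'$, that is, $\omega_T(|f|)=0$, for $\Pi$-almost all $\omega_T$. Therefore $\sigma(|f|)=0$ and $K=L$.

For the necessity, suppose that (\ref{BM}) holds in $\R^n$. Then it holds in $\R^2$. To see this when $n\ge3$, note that for $K,L\in\Ke^2$, the $L_p$ combination of $K\times sB^{n-2}$ and $L\times sB^{n-2}$ is contained in $K_t\times sB^{n-2}$. By monotone convergence, $\V(K\times sB^{n-2})\to c\,\V(K)$ as $s\to\infty$, where $c=c(n,q)$ is positive, and finite because $q<2$. So we may pass to the limit in (\ref{BM}). Now Lemma~\ref{second}, (\ref{rect}), and Lemma~\ref{Jlemma} give $q-p\le\Lambda(q)$.
\end{proof}

\begin{remark}
Symmetry is essential for every $p<q<1$. Apply (\ref{BM}) with $t=1/2$ to $K=sB^{n-1}\times[-a,b]$ and $L=-K$, where $0<a<b$, and let $s\to\infty$. One finds that the $p$th mean of $a$ and $b$ is at least their $q$th mean, so $p\ge q$.
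\end{remark}

By polarity, Theorem~\ref{main} is a statement about radial addition. For $D,D'\in\Ke^n$ and $s>0$, let $D\,\widetilde+_s\,D'$ be the star body with radial function $(\rho_D^s+\rho_{D'}^s)^{1/s}$. Let $w_r(D)$ be the $r$th mean of $h_D$ with respect to $\sigma$. Taking $K$ and $L$ to be the polar bodies of $D$ and $D'$, $p=-s$, and $q=-r$, we obtain the following result.

\begin{corollary}
Let $r>-1$ and $s>0$. The inequality
$$w_r\bigl(\conv(D\,\widetilde+_s\,D')\bigr)^s\le w_r(D)^s+w_r(D')^s$$
holds for all $D,D'\in\Ke^n$ if and only if $s\le r+\Lambda(-r)$.
\end{corollary}

For the geometric mean width ($r=0$) the optimal exponent is $s=1$, which is ordinary radial addition. For the mean width ($r=1$) it is $s=2$.

\section{Minkowski-type problems and uniqueness results}\label{secMink}

Let $\psi:(0,\infty)\to(0,\infty)$ be continuous. For $G(t,u)=G_q(t)$, the general dual Orlicz curvature measure of \cite[Definition~3.1]{GHWXY} is given by
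$$d\C_{G,\psi}(K,u)=\frac{d\C_{0,q}(K,u)}{\psi(h_K(u))}.$$
The Minkowski problem \cite[Problem~6.3]{GHWXY} prescribes this measure up to a constant factor, and the solution in \cite[Theorem~6.4]{GHWXY} is found among bodies with a given dual volume. The next theorem is the corresponding uniqueness statement.

\begin{theorem}\label{orlicz}
Let $q<1$, let $G=G_q$, and suppose that $\psi(t)/t^p$ is nondecreasing for some $p\ge p_*(q)$. Let $K,L\in\Ke^n$ satisfy $\V(K)=\V(L)$, and assume \eqref{E}. If $\C_{G,\psi}(K,\cdot)$ and $\C_{G,\psi}(L,\cdot)$ are proportional, then $K=L$.
\end{theorem}

\begin{proof}
Let $\varphi(t)=\int_1^t\psi(s)s^{-1}\,ds$. For all $a,b>0$, the hypothesis on $\psi$ gives
$$\varphi(b)-\varphi(a)\ge\frac{\psi(a)}{a^p}\int_a^bs^{p-1}\,ds=\psi(a)\,G_p(b/a).$$
By Theorem~\ref{main},
\begin{equation}\label{OM}
\int_{\sphere}\bigl(\varphi(h_L)-\varphi(h_K)\bigr)\,d\C_{G,\psi}(K,\cdot)\ge\int_{\sphere}G_p(h_L/h_K)\,d\C_{0,q}(K,\cdot)\ge0.
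\end{equation}
Interchanging $K$ and $L$ and using the proportionality of the measures, we see that the left-hand side of (\ref{OM}) is also nonpositive. Thus equality holds in (\ref{M}). So $K$ and $L$ are dilatates with the same dual volume, and $K=L$.
\end{proof}

We need an existence lemma, both to show that the threshold is sharp and to complete the solution of the Minkowski problem. Its proof is the usual variational one. For $-1<p<0$ and $q<1+p$, the existence of a solution is due to Mui \cite{Mui1,Mui2}; see also \cite{HLYZ18,HZ}.

\begin{lemma}\label{exist}
Let $q<1$ and $p<0$. Let $\mu$ be a nonzero finite even Borel measure on $\sphere$, not concentrated on a great subsphere. Suppose that $p>q-1$ or that $\mu$ vanishes on all great subspheres. Then
$$\mathcal F(K)=\V(K)^{-p}\int_{\sphere}h_K^p\,d\mu$$
attains its maximum on $\Ke^n$, and $\C_{p,q}(K,\cdot)$ is proportional to $\mu$ for each maximizer $K$.
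\end{lemma}

\begin{proof}
Let $\mathcal D$ be the compact class of origin-symmetric compact convex sets $D$ with $\max_{x\in D}|x|=1$, and define $v(D)$ by $G_q(v(D))=\sigma(G_q(1/h_D))$. We have $|\langle e,\cdot\rangle|\le h_D\le1$ for some $e\in\sphere$. Since $q<1$, the integrands are uniformly integrable, so $v$ is positive, finite, and continuous on $\mathcal D$. For each $u$, $\rho_D(u)$ is upper semicontinuous in $D$. By Fatou's lemma, $v(D)^{-p}\int\rho_D^{-p}\,d\mu$ attains a positive maximum at some $D\in\mathcal D$. For sets with interior points this quantity equals $\mathcal F(D^*)$, and $\mathcal F$ is invariant under dilatations. So the maximum of $\mathcal F$ is attained if $D$ has interior points.

Suppose that $D$ lies in a proper subspace $E$. Then $\mu(E\cap\sphere)>0$, so $p>q-1$. Replacing $D$ by $\conv(D\cup\ee B^n)$ increases $\int\rho_D^{-p}\,d\mu$ by at least $\ee^{-p}\mu(\sphere\setminus E)$. It decreases $G_q(v(D))$ by
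$$\int_0^\ee\sigma(\{h_D<s\})\,s^{-q-1}\,ds=O(\ee^{1-q})=o(\ee^{-p}).$$
For small $\ee$, this contradicts maximality.

Let $K$ maximize $\mathcal F$, let $g\in C(\sphere)$ be even, and let $h_\ee=h_Ke^{\ee g}$. As $p<0$, we have $\V([h_\ee])^{-p}\int h_\ee^p\,d\mu\le\mathcal F([h_\ee])\le\mathcal F(K)$, with equality at $\ee=0$. Differentiating by means of (\ref{var}), we find that $\gamma_K$ is proportional to $h_K^p\,d\mu$.
\end{proof}

We can now answer the question in the introduction.

\begin{theorem}\label{unique}
Let $n\ge2$ and $p\neq q$, and consider the equation
\begin{equation}\label{same}
\C_{p,q}(K,\cdot)=\C_{p,q}(L,\cdot),\qquad K,L\in\Ke^n.
\end{equation}

\noindent{\rm(i)} If $q<1$, $p\ge p_*(q)$, and \eqref{E} holds, then \eqref{same} implies that $K=L$.

\noindent{\rm(ii)} If $q<1$ and $p<p_*(q)$, then \eqref{same} holds for some $K\ne L$. The common measure can be chosen to have a positive $C^\infty$ density.

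\noindent{\rm(iii)} If $q\ge1$ and $p<0$, then \eqref{same} holds for some $K\neq L$.
\end{theorem}

\begin{proof}
(i) Choose $c>0$ so that $\V(cL)=\V(K)$. Theorem~\ref{orlicz} with $\psi(t)=t^p$ gives $K=cL$. Then $c^{q-p}=1$ by (\ref{same}), so $c=1$.

By homogeneity, for (ii) and (iii) it suffices to find two bodies that are not dilatates and whose measures are proportional.

(ii) Here $p<0$. By Theorem~\ref{main} and Lemma~\ref{equiv}(i), inequality (\ref{M}) fails for some pair $K,K'\in\Ke^n$. Both sides are continuous in $K$, so we may assume that $K$ has $C^\infty$ boundary and positive curvature. Then $d\mu=h_K^{-p}\,d\gamma_K$ has a positive $C^\infty$ density and is proportional to $\C_{p,q}(K,\cdot)$. For this $\mu$, the failure of (\ref{M}) says that $\mathcal F(K')>\mathcal F(K)$. Hence the maximizer $L$ provided by Lemma~\ref{exist} is not a dilatate of $K$, although $\C_{p,q}(L,\cdot)$ is proportional to $\mu$.

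(iii) For $0<t<1$, consider the truncated double cones
$$D_t=\{(y,s)\in\R^{n-1}\times\R:\ |y|+|s|\le1,\ |s|\le t\},$$
no two of which are dilatates. By symmetry, $\C_{p,q}(D_t,\cdot)=a(t)\mu_1+b(t)\mu_2$, where $\mu_1$ and $\mu_2$ are the uniform probability measures on $\{u\in\sphere:|u_n|=1\}$ and $\{u\in\sphere:|u_n|=1/\sqrt2\}$. The functions $a$ and $b$ are positive and continuous. By (\ref{Cpq}), $b(t)\ge ct$ for some $c>0$, and
$$a(t)=\frac2n\,t^{1-p}\int_{|y|\le1-t}\bigl(t^2+|y|^2\bigr)^{(q-n)/2}\,dy.$$
The integral tends to $0$ as $t\to1$. Since $q\ge1$, it is $O(\log(1/t))$ as $t\to0$. As $p<0$, the ratio $a(t)/b(t)$ tends to $0$ at both ends of $(0,1)$, so it takes some value twice.
\end{proof}

\begin{remark}
For the rectangle $K=[-a,a]\times[-b,b]$, the measure $\C_{-2,-1}(K,\cdot)$ has mass $ab/\sqrt{a^2+b^2}$ at each of the four edge normals. So (\ref{E}) cannot be omitted from Theorem~\ref{unique}(i) when $n=2$. We do not know whether it can be omitted when $n\ge3$.
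\end{remark}

Since $p_*(q)\ge q-1$, Lemma~\ref{exist} and Theorem~\ref{unique}(i) combine to give a full analog of Minkowski's theorem for symmetric bodies.

\begin{corollary}\label{bij}
Let $q<1$, $p_*(q)<p<0$, and $p\neq q$. Then $K\mapsto\C_{p,q}(K,\cdot)$ is a bijection from $\Ke^n$ onto the set of nonzero finite even Borel measures on $\sphere$ that are not concentrated on a great subsphere.
\end{corollary}

The $L_p$ integral curvature of $K$ defined in \cite{HLYZ18} equals $n\,\C_{p,0}(K^*,\cdot)$; see \cite{LYZ}. As $p_*(0)=-1$, we have the following result on the $L_p$ Aleksandrov problem.

\begin{corollary}
Let $n\ge2$ and $p\ne0$. Every body in $\Ke^n$ is determined within $\Ke^n$ by its $L_p$ integral curvature if and only if $p\ge-1$.
\end{corollary}

Finally, the restriction $q<1$ is forced if negative exponents are to be allowed in the inequalities.

\begin{corollary}\label{fail}
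If $q\ge1$ and $p<0$, then neither \eqref{BM} nor \eqref{M} holds in $\R^n$.
\end{corollary}

\begin{proof}
Otherwise, by Lemma~\ref{equiv}, inequality (\ref{M}) would hold for $p/2$, with equality only for dilatates. This is all that the proofs of Theorems~\ref{orlicz} and~\ref{unique}(i) use. They would therefore yield uniqueness for $(p/2,q)$, contradicting Theorem~\ref{unique}(iii).
\end{proof}

By Lemmas~\ref{equiv} and~\ref{prekopa}, the logarithmic Brunn-Minkowski inequality in $\R^n$ from \cite{OAI,LSX} implies (\ref{BM}) and (\ref{M}) for $p\ge0$ and $1\le q\le n$. Granting that result, which has not been used above, and setting $p_*(q)=0$ for $1\le q\le n$, we conclude from Theorem~\ref{main} and Corollary~\ref{fail} that for every $q\le n$, the two inequalities hold in $\R^n$ precisely when $p\ge p_*(q)$. The proof of Theorem~\ref{local} depends on the norm in (\ref{PDE}) being Euclidean, and we leave open the threshold for the general norms allowed in \cite{GHWXY,LYZ}.

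\end{document}
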